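# Certifying a quantum dimension in an unknown basis is as costly as tomography

Claude

*Autonomous unpublished manuscript*

**Abstract.** Relative-belief dimension certification selects a small Hilbert space for an unknown state once a truncation basis has been chosen. We remove that choice and determine, up to logarithms, how much data is then required. A state of rank $r$ in dimension $D$ can be certified to leak at most $\varepsilon$ out of an $r$-dimensional subspace with $\widetilde O(Dr^2/\varepsilon)$ single-copy measurements. Our main result is that no adaptive single-copy protocol does better, beyond logarithmic factors, whenever $\mathrm{polylog}(D/\varepsilon)\le r\le D/2$. With measurements fixed in advance, the optimal cost is $\widetilde\Theta(Dr^2/\varepsilon^2)$. Both lower bounds hold even if one only wishes to certify the dimension $D/2$. They improve on the previous lower bounds $\Omega(\sqrt D)$ and $\widetilde\Omega(r^2/\varepsilon)$, and show that collective measurements save a full factor of $D$.

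*Introduction.*—Tomography, compression and many security arguments begin with the claim that a state $\varrho$ occupies a small Hilbert space. Teo *et al.* [1,2] proposed to base this claim on relative belief (RB) [3], by accepting the smallest dimension whose posterior probability exceeds its prior probability. Their protocol works in a prescribed truncation basis, and it does not bound the weight of $\varrho$ outside the selected space. They name the search for the best basis, and hence for the smallest space, as the next goal.

The basis-free problem is known as rank testing. With collective measurements on many copies, $O(r^2/\varepsilon)$ copies suffice [4]. This was recently shown to be nearly optimal [5,6].

Experiments such as those of Ref. [1] measure one copy at a time, and here a large gap has remained. Tomography gives the upper bounds $\widetilde O(Dr^2/\varepsilon)$ with adaptive measurements [7] and $O(Dr^2/\varepsilon^2)$ without [8]. The best lower bounds known to us are the collective one and $\Omega(\sqrt D)$ [9]. Lower bounds for learning the state [10] do not carry over to a yes-or-no question.

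The closest work in method is that of Liu [11]. It shows that estimating a fixed moment $\mathrm{tr}\,\varrho^k$ takes $\Theta(D^{\,j/(j+1)})$ single copies, with $j=\lceil\log_2k\rceil$. That argument concerns fewer than $D$ copies of states obeying $\varrho\ge 1/(2D)$, so it does not cover states of low rank.

In this work we close the gap, up to logarithms, for all ranks above a polylogarithmic threshold. We first give a basis-free RB protocol with a finite-sample guarantee, assembled from known ingredients. We then prove the new part, which is that no single-copy protocol can be substantially cheaper.

*Basis-free dimension certification.*—Define the *leakage* of a state on $\mathbb C^D$ by

$$
\tau_d(\varrho)=\min_{P}\ \mathrm{tr}\{\varrho(1-P)\},\tag{1}
$$

where $P$ ranges over projectors of rank $d$. It is the sum of the $D-d$ smallest eigenvalues, and also the trace distance to the states of rank at most $d$. To certify the dimension $d$ is to assert $\tau_d(\varrho)\le\varepsilon$.

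The protocol has two stages. The first uses part of the copies to choose an ordered orthonormal basis. The second measures $N_{\rm v}$ fresh copies in that basis. Let $q_d\ge\tau_d(\varrho)$ be the probability of an outcome with label above $d$, and let $k_d$ be the number of such outcomes observed.

With a uniform prior on $q_d$, the posterior-to-prior ratio of the *unfavorable* hypothesis $q_d>\varepsilon$ is

$$
\mathrm{RB}_d=\frac{\Pr[\mathrm{Bin}(N_{\rm v}+1,\varepsilon)\le k_d]}{1-\varepsilon}.\tag{2}
$$

We report the smallest $\hat d$ with $\mathrm{RB}_{\hat d}\le\alpha$, and $\hat d=D$ if there is none.

**Theorem 1.** *Let $0<\varepsilon,\alpha\le1/2$.*

*(a) For every state and every first stage, $\Pr[q_{\hat d}>\varepsilon]\le\alpha$.*

*(b) There is an adaptive single-copy first stage using $\widetilde O(Dr^2/\varepsilon)$ copies with the following property. If $\mathrm{rank}\,\varrho\le r$ and $N_{\rm v}\ge12\ln(2/\alpha)/\varepsilon$, then $\hat d\le r$ with probability at least $0.99-\alpha$.*

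*Proof.* (a) Condition on the basis. Equation (2) gives $\mathrm{RB}_d\ge\Pr[\mathrm{Bin}(N_{\rm v},\varepsilon)\le k_d]$, which is the one-sided Clopper–Pearson tail [12]. Hence $\Pr[\mathrm{RB}_d\le\alpha]\le\alpha$ whenever $q_d>\varepsilon$. Both $q_d$ and $\mathrm{RB}_d$ are nonincreasing in $d$. A false report therefore forces $\mathrm{RB}_{d^*}\le\alpha$ at the largest $d^*$ with $q_{d^*}>\varepsilon$.

(b) For rank at most $r$, the algorithm of Ref. [7] uses $\widetilde O(Dr^2/\gamma)$ single copies to reach relative entropy at most $\gamma$ with probability $0.99$. Its estimate $\hat\varrho$ then has squared fidelity $F\ge1-\gamma$ with $\varrho$. Take $\gamma=\varepsilon/16$ and the eigenbasis of $\hat\varrho$, in decreasing order.

Monotonicity of the fidelity under measurement gives first $\tau_r(\hat\varrho)\le\gamma$, and then

$$
\arcsin\sqrt{q_r}\le\arcsin\sqrt{\tau_r(\hat\varrho)}+\arccos\sqrt F\le2\arcsin\sqrt\gamma .
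$$

Thus $q_r\le\varepsilon/4$. By Chernoff's bounds, $k_r\le N_{\rm v}\varepsilon/2$ except with probability $e^{-N_{\rm v}\varepsilon/12}\le\alpha$. In that case $\mathrm{RB}_r\le2e^{-N_{\rm v}\varepsilon/8}\le\alpha$. ∎

Part (a) assumes nothing about $\varrho$. A poor first stage can enlarge $\hat d$, but cannot invalidate the certificate.

There is also a nonadaptive test. The least-squares estimator for the uniform rank-one POVM has operator-norm error at most $\gamma$, with probability $0.99$, after $O(D/\gamma^2)$ copies [8]. Take $\gamma=\varepsilon/(2r)$ and accept when its $r$ largest eigenvalues sum to at least $1-\varepsilon/2$. This separates rank at most $r$ from $\tau_r>\varepsilon$ with $O(Dr^2/\varepsilon^2)$ copies.

*The cost of a certificate.*—A *single-copy protocol* applies an arbitrary POVM to each copy and keeps only classical records. It is *adaptive* if the POVMs may depend on earlier outcomes. It is *nonadaptive* if they are all fixed in advance, possibly using a random seed.

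**Theorem 2.** *There are absolute constants $c,C>0$ with the following property. Let*

$$
0<\varepsilon\le\tfrac1{40},\qquad K=\lceil\ln(D/\varepsilon)\rceil,\qquad CK^8\le r\le D/2 .
$$

*Suppose that a single-copy protocol on $N$ copies accepts every state of rank at most $r$ with probability at least $2/3$. Suppose also that it accepts every state with $\tau_{\lfloor D/2\rfloor}>\varepsilon$ with probability at most $1/3$. Then*

$$
N\ge\frac{c\,Dr^2}{\varepsilon K^{14}}\quad\text{(adaptive)},\qquad
N\ge\frac{c\,Dr^2}{\varepsilon^2K^{14}}\quad\text{(nonadaptive)}.\tag{3}
$$

Since $\tau_r\ge\tau_{\lfloor D/2\rfloor}$, these bounds apply in particular to rank testing. In the stated range, the copy complexity is therefore as follows.

| Measurements | Previous lower bound | Optimal cost |
|---|---|---|
| Collective | $\widetilde\Omega(r^2/\varepsilon)$ | $\widetilde\Theta(r^2/\varepsilon)$ [4,6] |
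| Single-copy, adaptive | $\widetilde\Omega(r^2/\varepsilon+\sqrt D)$ [6,9] | $\widetilde\Theta(Dr^2/\varepsilon)$, this work |
| Single-copy, nonadaptive | $\widetilde\Omega(r^2/\varepsilon+\sqrt D)$ [6,9] | $\widetilde\Theta(Dr^2/\varepsilon^2)$, this work |

The theorem covers every rule for processing the data, whatever prior or measure of evidence it uses.

*Hiding white noise behind a low-rank state.*—We outline the argument here and give the full proof in the Supplemental Material. A random state of rank at most $r$ is deformed continuously into one that contains white noise of weight proportional to $\varepsilon$. We show that the distribution of the measurement record barely moves.

Moment matching goes back to classical distribution testing [13] and underlies Refs. [5,6]. From Liu [11] we take the idea of differentiating along a moment-preserving path of Gaussian ensembles with a trace cutoff. The martingale structure of the resulting terms and the random-coloring identity used below also appear there.

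Three further steps are needed. First, we construct a path that turns low-rank weight into white noise while preserving $K$ moments. Second, we reduce the derivative exactly to one term of order $K+1$, whose operator norm can be controlled for $N\gg D$.

The third step addresses an obstacle specific to low rank. Such a state has a large kernel, and an observer who found a single direction in it could look for the noise there. We prove that, below the threshold (3), an adaptive observer essentially never finds a nearly empty direction.

*Discussion.*—In a good basis known beforehand, the second stage alone certifies a dimension with $O(\ln(1/\alpha)/\varepsilon)$ copies. Without that knowledge, certification costs as much as learning the state to infidelity $\varepsilon$, up to logarithms. This remains true for the modest claim that one qubit can be discarded. Reusing a fixed tomographic dataset costs a further factor of $1/\varepsilon$.

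The lower bounds are worst-case and asymptotic, and we have not optimized the constants or the powers of $K$. Some restriction on $r$ is necessary, because for $r=1$ and fixed $\varepsilon$ purity estimation needs only $O(\sqrt D)$ copies [11]. The optimal cost for intermediate ranks below our threshold is left open.

## Supplemental Material

### A. A moment-preserving path

**Lemma 1.** *Let $K\ge2$ and $M=K^6$. There are smooth functions $y_1,\dots,y_K:[0,1]\to(0,2/K)$ with $\sum_ly_l(t)=1$ and $\sum_l\int_0^1|\dot y_l|\,dt\le2$, such that*

$$
\sum_{l=1}^Ky_l(t)^k+M\Big(\frac{1-t}{M}\Big)^k
$$

*is independent of $t$ for $2\le k\le K$.*

*Proof.* Put $s=1-t$ and $T(y)=T_K(Ky-1)$, where $T_K$ is the Chebyshev polynomial. The roots of $T$ sum to $1$. Define

$$
E(z)=\exp\Big(\sum_{k\ge2}\frac{z^k}{kM^{k-1}}\Big)=1+\sum_{k\ge2}e_kz^k,\qquad e_k\ge0 .
$$

Let $P_s(y)$ be the polynomial part of $T(y)E(s/y)$, expanded at $y=\infty$.

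By Taylor's theorem, the polynomial part of $T(y)/y^k$ equals $T^{(k)}(\xi)/k!$ for some $\xi\in[0,y]$. Markov's inequality for polynomials gives $|T^{(k)}|\le K^{3k}$ on $[0,2/K]$. On this interval, therefore,

$$
|P_s-T|\le\sum_{k\ge2}\frac{e_kK^{3k}}{k!}\le\frac{E(K^3)-1}{2}\le\frac{e^{4/7}-1}{2}<1 .
$$

The polynomial $T$ alternates between $\pm1$ at $K+1$ points of the interval. Hence $P_s$ has $K$ simple roots $y_l$ in $(0,2/K)$, and they depend smoothly on $s$.

Write $y_l^0$ for the roots of $T$. By construction,

$$
\prod_l(1-zy_l)\equiv E(sz)\prod_l(1-zy_l^0)\pmod{z^{K+1}} .
$$

Comparing the coefficients of the logarithms gives the claims about the power sums.

Finally, fix $y$ with $T(y)\neq0$. Then $P_s(y)$ is a nonzero polynomial in $s$ of degree at most $K$, so the roots visit the level $y$ at most $K$ times in total. Integrating over $y\in(0,2/K)$ bounds their total variation by $2$. ∎

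### B. The hard ensembles

Set

$$
n=D-1,\qquad\delta=5\varepsilon,\qquad\eta=e^{-4K},\qquad u=40K^2 .
$$

Take $\kappa=\delta$ for adaptive protocols and $\kappa=1/8$ for nonadaptive ones. In both cases $\delta\le\kappa\le1/8$. We shall derive a contradiction from

$$
N\le\frac{c_0\,n\kappa r^2}{\delta^2K^{14}},\tag{S1}
$$

where $c_0\le1$ is a small absolute constant. This proves Eq. (3) with $c=c_0/400$.

We take $C$ sufficiently large. Since $K\ge\ln C$, this makes $K$ large too. Note that $n\le e^K$, $N\le e^{3K}$ and $n\ge r\ge CK^8$.

*States.* Introduce weights $\lambda_j(t)$ of two kinds.

- There are $m=\lceil r/4\rceil$ *fixed* weights, each equal to $\kappa/m$.
- The *moving* weights are $J=\lfloor r/(4M)\rfloor$ repetitions of one list. It consists of the $K$ numbers $\delta y_l(t)/(2J)$ and of $M$ copies of $\delta(1-t)/(2JM)$.

There are at most $r-1$ weights in all, and the moving ones are at most $\lambda_*=8\delta K^5/r$. Put $\beta(t)=\eta+\delta t/2$. Lemma 1 gives

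$$
\sum_j\lambda_j+\beta=\kappa+\delta+\eta,\qquad
\sum_j\dot\lambda_j\lambda_j^{k-1}=0\quad(2\le k\le K),\tag{S2}
$$

$$
\int_0^1\Big(\sum_j|\dot\lambda_j|+|\dot\beta|\Big)dt\le2\delta\le\tfrac14 .\tag{S3}
$$

Let $G=(g_j)$ consist of independent complex Gaussian vectors in $\mathbb C^n$, with mean zero and covariance $1/n$ times the identity. Write $\mathbb E$ for the average over $G$. On $\mathbb C^n\oplus\mathbb C|0\rangle$, define

$$
W=\sum_j\lambda_jg_jg_j^\dagger+\frac\beta n\,1,\qquad
\varrho_t=W\oplus(1-\mathrm{tr}\,W)|0\rangle\langle0| .\tag{S4}
$$

This is a state whenever $\mathrm{tr}\,W\le1$.

Fix a smooth cutoff $0\le\chi\le1$ with $|\chi'|\le20$, equal to $1$ below $2/5$ and to $0$ above $1/2$. It is always evaluated at $\mathrm{tr}\,W$. If every $|g_j|^2\le3/2$, then $\mathrm{tr}\,W\le2/5$. A Chernoff bound therefore gives

$$
\Pr[\mathrm{tr}\,W>2/5]\le re^{-n/12}.\tag{S5}
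$$

The endpoints have the following properties whenever $\mathrm{tr}\,W\le1/2$.

- Moving the weight $\eta$ onto $|0\rangle$ shows that $\varrho_0$ is within trace distance $\eta$ of a state of rank at most $r$.
- The state $\varrho_1$ has at least $n$ eigenvalues exceeding $\delta/(2n)$. Hence $\tau_{\lfloor D/2\rfloor}(\varrho_1)\ge(n-D/2)\delta/(2n)>\varepsilon$.

*Records.* All these states are block diagonal, so we may pinch and refine each POVM. Its outcomes are then the *flag* $|0\rangle\langle0|$ and operators $w\,vv^\dagger$, with unit vectors $v\in\mathbb C^n$ and $\sum w\,vv^\dagger=1$. The original outcome is recovered by classical randomization, and nonadaptivity is preserved.

We fix all internal randomness, since the bounds below are uniform in it. For continuous outcomes, sums become integrals.

A record $x=(x_1,\dots,x_N)$ determines the POVMs used. Its likelihood is $F_x(W)=\prod_if_i$, where each $f_i$ is affine in $W$. Let $\Gamma_i$ be the gradient of $f_i$, and put $B_i=\Gamma_i/f_i$. Explicitly,

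$$
\begin{aligned}
\text{outcome }v:&\quad f_i=w\,v^\dagger Wv,&&B_i=\frac{vv^\dagger}{v^\dagger Wv};\\
\text{flag}:&\quad f_i=1-\mathrm{tr}\,W,&&B_i=-\frac{1}{1-\mathrm{tr}\,W}\,1 .
\end{aligned}
$$

For fixed $t$, let $Q$ be the joint law of $(G,x)$ restricted to $\mathrm{tr}\,W\le1/2$, without renormalization. Its mass is at most $1$. On its support we have the crude bound

$$
\sum_i\|B_i\|\le Nn/\eta\le e^{8K}.\tag{S6}
$$

### C. Dark directions and concentration

Put $h=5n/\kappa\le e^K$ and $R=2\sqrt{Nhu}+2hu$.

**Lemma 2.** *For every $t$ and every fixed set $I\subseteq\{1,\dots,N\}$,*

$$
Q\Big(\Big\|\sum_{i\in I}B_i\Big\|>R\Big)\le e^{8K-u}.
$$

*Proof.* Let $G_0$ be the $n\times m$ matrix whose columns are the vectors with fixed weights. Call a unit vector $v$ *dark* if $n|G_0^\dagger v|^2<m/4$. If $v$ is not dark, then $v^\dagger Wv\ge\kappa/(4n)$. The flag is never called dark.

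**Step 1: a bounded martingale.** For the POVM of round $i$, define

$$
\Delta_i=\sum_{v\ \rm dark}w\,vv^\dagger,\qquad\omega_i=\mathrm{tr}\,\Delta_i,\qquad
\widetilde B_i=B_i\mathbf 1\{x_i\text{ not dark}\}+\Delta_i .
$$

Condition on $G$ and on the earlier outcomes. By completeness of the POVM, $\widetilde B_i$ has mean zero. Its norm is at most $4n/\kappa+1\le h$. Its second moment is bounded by

$$
\sum_{v\ \rm not\ dark}\frac{w\,vv^\dagger}{v^\dagger Wv}+\frac{1}{1-\mathrm{tr}\,W}\le h .
$$

We use the matrix Freedman inequality [14]. It concerns Hermitian $n\times n$ martingales with increments of norm at most $h$ and predictable quadratic variation of norm at most $\sigma^2$. Their norm ever reaches $y$ with probability at most $2n\exp[-y^2/(2\sigma^2+2hy/3)]$.

Taking $\sigma^2=Nh$ and $y=R-1$ gives, for every fixed $I$,

$$
Q\Big(\max_{i\le N}\Big\|\sum_{l\in I,\,l\le i}\widetilde B_l\Big\|>R-1\Big)\le2ne^{-u}.\tag{S7}
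$$

Let $\mathcal G_i$ be the event that, for every $l\le i$, the outcome $x_l$ is not dark, $\omega_l\le1/N$, and $\|\sum_{l'\le l}\widetilde B_{l'}\|\le R-1$. On $\mathcal G_i$ we have $\|\sum_{l\le i}B_l\|\le R$. The central estimate is

$$
\int\omega_i\,\mathbf 1_{\mathcal G_{i-1}}\,dQ\le ne^{-u}.\tag{S8}
$$

**Step 2: Eq. (S8) for nonadaptive protocols.** For fixed $v$, the variable $n|G_0^\dagger v|^2$ has the Gamma distribution of shape $m$. So $v$ is dark with probability at most $(e^{3/4}/4)^m\le e^{-u}$. The POVMs do not depend on $G$, and $\sum w=n$. This gives Eq. (S8).

**Step 3: Eq. (S8) for adaptive protocols.** Fix a record $x_1,\dots,x_{i-1}$, its likelihood $F=\prod_{l<i}f_l$, and a unit vector $v$. Let $A$ be the set of $G$ for which $\mathrm{tr}\,W\le1/2$, the event $\mathcal G_{i-1}$ holds, and $v$ is dark. We claim that

$$
\mathbb E[\mathbf 1_AF(W)]\le e^{-u}\,\mathbb E[\mathbf 1\{\mathrm{tr}\,W\le1\}F(W)].\tag{S9}
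$$

Summing over the vectors $v$ of the next POVM with their weights $w$, and then over the records, yields Eq. (S8).

To prove the claim, we perturb $G$ so that $v$ becomes slightly brighter. The prior gains more from this than the likelihood loses. Bounding the likelihood of a randomly perturbed state by Jensen's inequality is familiar from tomography lower bounds [15].

Put $a=G_0^\dagger v\in\mathbb C^m$. Choose $\zeta$ uniformly among the vectors orthogonal to $a$ with $|\zeta|^2=u/n$. Replace $G_0$ by $G_0+v\zeta^\dagger$, and call the resulting operator $W'$.

*The prior.* The vector $a$ is independent of $(1-vv^\dagger)G_0$ and of the other columns, which are all unchanged. The rule $a\mapsto a+\zeta$ is unitarily covariant and sends $Y=n|a|^2$ to $Y+u$. The density of $Y$ is $p(Y)\propto Y^{m-1}e^{-Y}$.

Since $m\ge64u$, for $Y<m/4$ we have

$$
\frac{p(Y)}{p(Y+u)}\le\exp\Big(u-\frac{(m-1)u}{m/4+u}\Big)\le e^{-2u}.
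$$

Thus the image of the prior restricted to $\{v\text{ dark}\}$ is at most $e^{-2u}$ times the prior. For every nonnegative function $\Phi$,

$$
\mathbb E[\mathbf 1\{v\text{ dark}\}\,\mathbb E_\zeta\Phi(W')]\le e^{-2u}\,\mathbb E\,\Phi(W).\tag{S10}
$$

*The likelihood.* Let $G\in A$ and $\mu=\kappa/(nm)$. Then

$$
W'-W=\frac\kappa m\big(v\zeta^\dagger G_0^\dagger+G_0\zeta v^\dagger\big)+u\mu\,vv^\dagger .
$$

Since $\zeta\perp a$, we have $\mathrm{tr}\,W'=\mathrm{tr}\,W+u\mu\le1$. Write $f_l(W')=f_l(W)(1+z_l)$, where

$$
z_l=ub_l+\xi_l,\qquad b_l=\mu\,v^\dagger B_lv .
$$

For a flag, $\xi_l=0$ and $-2\mu\le b_l<0$. For an outcome $v_l$, which is not dark, $0\le b_l\le4/m$ and

$$
\xi_l=\frac{2\kappa}{m}\,\frac{\mathrm{Re}\big[(v_l^\dagger v)\,\zeta^\dagger G_0^\dagger v_l\big]}{v_l^\dagger Wv_l}.
$$

We have $(\kappa/m)|G_0^\dagger v_l|^2\le v_l^\dagger Wv_l$, and $\zeta$ is isotropic in $m-1$ dimensions. It follows that

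$$
\xi_l^2\le4ub_l\le\tfrac14,\qquad\mathbb E_\zeta\xi_l=0,\qquad\mathbb E_\zeta\xi_l^2\le\frac{4ub_l}{m-1}.
$$

In both cases, then, $z_l\ge-1/2$ and $\mathbb E_\zeta z_l^2\le12u^2|b_l|/m$.

On $\mathcal G_{i-1}$ we have $|\sum_lb_l|\le\mu R$. Only flags contribute negative terms, so $\sum_l|b_l|\le\mu R+4\mu N$. Jensen's inequality and the bound $\ln(1+z)\ge z-z^2$, valid for $z\ge-1/2$, give

$$
\ln\mathbb E_\zeta\frac{F(W')}{F(W)}\ge-u\Big[\mu R+\frac{12u}{m}(\mu R+4\mu N)\Big].
$$

Here $\kappa=\delta$, so Eq. (S1) reads $N\kappa/n\le c_0r^2/K^{14}$. Consequently,

$$
\mu R\le\frac{8\sqrt{200c_0}}{K^6}+\frac{1600K^2}{r},\qquad
\frac{u\mu N}{m}\le\frac{640c_0}{K^{12}} .
$$

The square bracket is therefore at most $1$, and $F(W)\le e^u\,\mathbb E_\zeta F(W')$ on $A$. Applying Eq. (S10) with $\Phi=F\,\mathbf 1\{\mathrm{tr}\,W\le1\}$ proves Eq. (S9).

**Step 4: conclusion.** Given $G$ and the past, a dark outcome in round $i$ has probability $\mathrm{tr}\{\Delta_iW\}\le\omega_i$. By Eq. (S8) and Markov's inequality, the event that $\mathcal G_{i-1}$ holds while $x_i$ is dark or $\omega_i>1/N$ has measure at most $(N+1)ne^{-u}$.

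Apply Eq. (S7) to both $\{1,\dots,N\}$ and $I$. Outside a set of measure

$$
(N^2+N+4)\,ne^{-u}\le e^{8K-u},
$$

no outcome is dark, $\sum_i\|\Delta_i\|\le1$, and $\|\sum_{i\in I}\widetilde B_i\|\le R-1$. These three facts imply the lemma. ∎

### D. Indistinguishability and proof of Theorem 2

Put $P_t(x)=\mathbb E[\chi F_x(W)]$. We show that

$$
\sum_x|P_1(x)-P_0(x)|\le e^{-K}.\tag{S11}
$$

*An exact formula for the derivative.* Fix $x$ and abbreviate $F=F_x$. Let $S_0=1$ and

$$
S_k=\sum_{i_1,\dots,i_k\ \rm distinct}B_{i_1}\cdots B_{i_k}.
$$

The product $FS_k$ is a polynomial in $W$. Each of its terms is $\Gamma_{i_1}\cdots\Gamma_{i_k}$ times the remaining factors $f_l$.

Gaussian integration by parts states that $\mathbb E[\bar g_{j,a}\Psi]=n^{-1}\mathbb E[\partial\Psi/\partial g_{j,a}]$ for each component $a$. Apply it to $\Psi=\chi\,(FS_kg_j)_a$ and sum over $a$. Because $\partial f_l/\partial g_{j,a}=\lambda_j(g_j^\dagger\Gamma_l)_a$, differentiating a remaining factor prepends one new index to the product. Hence

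$$
\mathbb E[\chi F\,g_j^\dagger S_kg_j]=\frac1n\mathbb E[\chi F\,\mathrm{tr}\,S_k]
+\frac{\lambda_j}{n}\mathbb E[\chi F\,g_j^\dagger S_{k+1}g_j]
+\frac{\lambda_j}{n}\mathbb E[\chi'F\,g_j^\dagger S_kg_j].\tag{S12}
$$

On the other hand,

$$
\dot P_t(x)=\sum_j\dot\lambda_j\,\mathbb E[\chi F\,g_j^\dagger S_1g_j]+\frac{\dot\beta}{n}\mathbb E[\chi F\,\mathrm{tr}\,S_1]+\mathbb E[\chi'F\,\mathrm{tr}\,\dot W].
$$

Insert Eq. (S12) successively for $k=1,\dots,K$. The coefficient of $\mathbb E[\chi F\,\mathrm{tr}\,S_k]$ is $n^{-k}\sum_j\dot\lambda_j\lambda_j^{k-1}$, with an additional $\dot\beta/n$ when $k=1$. All these coefficients vanish by Eq. (S2). What remains is

$$
\dot P_t(x)=\sum_j\dot\lambda_j\Big(\frac{\lambda_j}{n}\Big)^K\mathbb E[\chi F\,g_j^\dagger S_{K+1}g_j]+\mathcal E(x),\tag{S13}
$$

$$
\mathcal E(x)=\sum_j\dot\lambda_j\sum_{k=0}^K\Big(\frac{\lambda_j}{n}\Big)^k\mathbb E[\chi'F\,g_j^\dagger S_kg_j]+\dot\beta\,\mathbb E[\chi'F].
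$$

*The cutoff term.* Write $V=\sum_j|\dot\lambda_j|+|\dot\beta|$. Equation (S6) gives $\|S_k\|\le e^{8Kk}$. Also $\mathbb E|g_j|^4\le2$, and $\sum_xF_x=1$ on the support of $\chi$. The Cauchy–Schwarz inequality and Eq. (S5) then yield

$$
\sum_x|\mathcal E(x)|\le20V(K+1)\,e^{8K^2}\sqrt{2re^{-n/12}}\le Ve^{-K},\tag{S14}
$$

where the last step uses $n\ge CK^8$.

*The main term.* Put $k=K+1$. Give each round an independent, uniformly random color from $\{1,\dots,k\}$, and let $X_a$ be the sum of the $B_i$ of color $a$. A tuple of distinct indices receives the colors $1,\dots,k$, in this order, with probability $k^{-k}$. A tuple with a repeated index never does. Therefore, as in Ref. [11],

$$
S_k=k^k\,\mathbb E_{\rm colors}[X_1\cdots X_k].
$$

For each fixed coloring, Lemma 2, Eq. (S6) and the Cauchy–Schwarz inequality give

$$
\int|g_j|^2\prod_{a=1}^k\|X_a\|\,dQ\le R^k+e^{8Kk}\sqrt{2k\,e^{8K-u}}\le2R^k .
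$$

Only moving weights contribute to Eq. (S13). The absolute value of its first term, summed over $x$, is thus at most $2VkR\,\theta^K$, where

$$
\theta=\frac{kR\lambda_*}{n}\le\frac{32K^6\delta}{r}\sqrt{\frac{5Nu}{n\kappa}}+\frac{160K^6u\,\delta}{\kappa r}
\le32\sqrt{200c_0}+\frac{6400}{C}.
$$

We used Eq. (S1), $\delta\le\kappa$ and $r\ge CK^8$. For small $c_0$ and large $C$, we have $\theta\le e^{-4}$ and $kR\le4ku\,e^{2K}\le e^{3K}$.

Together with Eq. (S14), this gives $\sum_x|\dot P_t(x)|\le3Ve^{-K}$. Integrating over $t$ with Eq. (S3) proves Eq. (S11).

*The contradiction.* Let $A_t$ be the $P_t$-mass of the accepted records, averaged over the internal randomness of the protocol.

Each state $\varrho_0$ in the support of $\chi$ is within trace distance $\eta$ of a state of rank at most $r$. It is therefore accepted with probability at least $2/3-N\eta\ge2/3-e^{-K}$. By Eq. (S5),

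$$
A_0\ge(2/3-e^{-K})(1-e^{-K}).
$$

Each state $\varrho_1$ in the support of $\chi$ has $\tau_{\lfloor D/2\rfloor}>\varepsilon$, so $A_1\le1/3$. But Eq. (S11) gives $|A_0-A_1|\le e^{-K}$, which is impossible for large $K$. Hence Eq. (S1) fails, and Theorem 2 follows. ∎

## References

[1] Y. S. Teo *et al.*, Evidence-based certification of quantum dimensions, Phys. Rev. Lett. **133**, 050204 (2024).

[2] Y. S. Teo *et al.*, Relative-belief inference in quantum information theory, arXiv:2406.03343.

[3] M. Evans, *Measuring Statistical Evidence Using Relative Belief* (CRC Press, 2015).

[4] R. O'Donnell and J. Wright, Quantum spectrum testing, Commun. Math. Phys. **387**, 1 (2021).

[5] M. Fanizza, R. O'Donnell, and C. Wadhwa, Spectrum estimation is almost as hard as tomography, arXiv:2607.29680.

[6] Q. Wang, A unified complexity framework for quantum property testing, arXiv:2608.02600.

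[7] S. T. Flammia and R. O'Donnell, Quantum chi-squared tomography and mutual information testing, Quantum **8**, 1381 (2024).

[8] M. Guţă, J. Kahn, R. Kueng, and J. A. Tropp, Fast state tomography with optimal error bounds, J. Phys. A **53**, 204001 (2020), proof of Theorem 2.

[9] O. Akresh, J. Beckey, and F. Leditzky, Tight universal bounds on quantum data hiding with multipartite Werner states, arXiv:2609.40332.

[10] A. Nayak and X. Zhou, Optimal low-rank quantum state tomography with bounded-sample joint measurements, arXiv:2609.10514.

[11] Z. Liu, Optimal single-copy estimation of quantum state moments, arXiv:2609.37781.

[12] C. J. Clopper and E. S. Pearson, The use of confidence or fiducial limits illustrated in the case of the binomial, Biometrika **26**, 404 (1934).

[13] Y. Wu and P. Yang, Minimax rates of entropy estimation on large alphabets via best polynomial approximation, IEEE Trans. Inf. Theory **62**, 3702 (2016).

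[14] J. A. Tropp, Freedman's inequality for matrix martingales, Electron. Commun. Probab. **16**, 262 (2011).

[15] S. Chen, B. Huang, J. Li, A. Liu, and M. Sellke, When does adaptivity help for quantum state learning?, Proc. IEEE FOCS (2023).
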